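\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jet}{\mathbf{j}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Two-ends Furstenberg inequality for curves]{A two-ends Furstenberg inequality for curves of every order, and a sharp discretized restricted projection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp two-ends Furstenberg inequality for $k$-parameter families of plane curves and their jets, for every $k$. It halves the exponent given by the maximal theorems of Wolff, Pramanik--Yang--Zahl, and Zahl. As a consequence we find, in every dimension and rank, the optimal size of the exceptional set in the discretized restricted projection theorem, outside a few short intervals. The main new tool is a transport inequality for branching functions.
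\end{abstract}

\maketitle

\section{Introduction}
Let $1\le m<k$, and let $\gamma\colon[0,1]\to\RR^k$ be a curve with
\begin{equation}\label{torsion}
\det\big(\gamma(\theta),\gamma'(\theta),\dots,\gamma^{(k-1)}(\theta)\big)\neq0\quad\text{for all }\theta.
\end{equation}
Up to a linear change of coordinates, the map
\[
\pi_\theta(z)=\big(z\cdot\gamma(\theta),\dots,z\cdot\gamma^{(m-1)}(\theta)\big)
\]
is the orthogonal projection onto the $m$-dimensional osculating space of $\gamma$ at $\theta$. F\"assler and Orponen \cite{FO} conjectured, for $k=3$, that Marstrand's theorem remains true when only these projections are allowed. For $m=1$ this was proved by K\"aenm\"aki, Orponen and Venieri \cite{KOV} when $\gamma$ is a circle, and in general by Pramanik, Yang and Zahl \cite{PYZ} and by Gan, Guth and Maldague \cite{GGM}. The case $m=2$ was settled in \cite{GGGHMW}. Gan, Guo and Wang \cite{GGW} then treated all dimensions.

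\begin{thm}[Gan--Guo--Wang]\label{GGWThm}
If $\gamma$ is smooth and $Z\subset\RR^k$ is Borel, then $\dim\pi_\theta(Z)=\min(\dim Z,m)$ for almost every $\theta$.
\end{thm}

Applications to homogeneous dynamics, beginning with \cite{LM}, use such theorems at a single scale $\delta$. One has a set $Z$ of dimension at most $m$, and asks for how many $\theta$ the projection shrinks $Z$ by a given factor $A$. When $k=2$, an $L^2$ argument bounds the measure of these $\theta$ by roughly $A^{-1}$, and a line segment attains this bound. The exceptional set of a segment is a single interval, however. Once a few short intervals are discarded, the correct bound is $A^{-2}$. This is much deeper: it follows from the two-ends inequality of Wang and Wu \cite{WW}, which rests on the solution of the Furstenberg set conjecture by Orponen and Shmerkin \cite{OS} and Ren and Wang \cite{RW}.

We determine the corresponding exponent for all $k$ and $m$. Throughout the paper,
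\[
d=m(k-m),\qquad n=\max(k-1,\,m+1),\qquad I_\delta=\delta\ZZ\cap[0,1),
\]
and $|\cdot|_\delta$ is the $\delta$-covering number.

\begin{thm}\label{projThm}
Let $\gamma$ be a $C^n$ curve satisfying \eqref{torsion}, and let $\eps>0$. Then the following holds for all sufficiently small $\delta>0$. Let $Z\subset B(0,1)\subset\RR^k$ be a nonempty finite set with
\begin{equation}\label{KTZ}
\#(Z\cap B)\le\delta^{-\eps}(r/\delta)^m\quad\text{for all balls $B$ of radius }r\ge\delta.
\end{equation}
Let $A\geq1$, and let $\Theta$ be the set of $\theta\in I_\delta$ for which some $Z_\theta\subset Z$ satisfies
\[
\#Z_\theta\ge\delta^\eps\#Z\quad\text{and}\quad|\pi_\theta(Z_\theta)|_\delta\le A^{-1}\#Z.
\]
Then for each $\rho\in[\delta,1]$ one can remove at most $\delta^{-5\eps}$ intervals of length $\rho$ from $\Theta$, so that the remaining set $\Theta'$ satisfies
\begin{equation}\label{projBound}
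\delta\,\#\Theta'\le\delta^{-14\eps}\rho^{-1}A^{-2/d}.
\end{equation}
The exponent $2/d$ cannot be increased.
\end{thm}

The choice $\rho\approx A^{-1/d}$ bounds the measure of the whole exceptional set by roughly $A^{-1/d}$. This is a single-scale form of Theorem \ref{GGWThm}, valid for $C^n$ curves. The point of \eqref{projBound} is that the exponent doubles when $\rho$ is close to $1$.

\subsection{A two-ends Furstenberg problem for curves}
Theorem \ref{projThm} is a consequence of an incidence estimate for nonlinear families of curves. The class of families we use extends the one introduced in \cite{PYZ}.

\begin{defn}\label{cinDef}
A set $\cF\subset C^n([0,1])$ is a \emph{cinematic family of order $k$}, with constant $K$, if $\|f\|_{C^n}\le K$ for all $f\in\cF$, and
\begin{equation}\label{cin}
\inf_\theta\sum_{j=0}^{k-1}\big|f^{(j)}(\theta)-g^{(j)}(\theta)\big|\ge K^{-1}\|f-g\|_{C^n}\quad\text{for all }f,g\in\cF.
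\end{equation}
\end{defn}

For $k=3$ and $m=1$ we have $n=2$, and \eqref{cin} is the condition in \cite[Definition 1.6]{PYZ}. It is satisfied by suitable arcs of circles. Bounded sets of polynomials of degree less than $k$ are cinematic of order $k$. We write $\jet f=(f,f',\dots,f^{(m-1)})$, so that $\theta\mapsto(\theta,\jet f(\theta))$ is a curve in $\RR^{m+1}$. When $m=1$ it is the graph of $f$.

\begin{defn}
A set $Y\subset I_\delta$ is \emph{$\lambda$-dense} if $\#Y\ge\lambda/\delta$. It is \emph{$(\rho,\eps)$-two-ends} if each interval of length $\rho$ contains at most $\delta^\eps\#Y$ of its points.
\end{defn}

Our main result is the following.

\begin{thm}\label{mainThm}
Let $1\le m<k$, $K\ge1$ and $\eps>0$. Then the following holds for all $\delta>0$ sufficiently small (depending only on $k,K,\eps$). Let $F$ be a finite cinematic family of order $k$ with constant $K$, and suppose that
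\begin{equation}\label{KT}
\#(F\cap B)\le\delta^{-\eps}(r/\delta)^m\quad\text{for all balls $B\subset C^n([0,1])$ of radius }r\ge\delta.
\end{equation}
Let $\lambda,\rho\in[\delta,1]$. For each $f\in F$, let $Y(f)\subset I_\delta$ be $\lambda$-dense and $(\rho,\eps)$-two-ends. Then the set $E=\{(\theta,\jet f(\theta))\colon f\in F,\ \theta\in Y(f)\}$ satisfies
\begin{equation}\label{mainBound}
|E|_\delta\ge\delta^{2\eps}(\rho\lambda)^{m(k-m)/2}\sum_{f\in F}\#Y(f).
\end{equation}
\end{thm}

We call $Y(f)$ the \emph{shading} of $f$. Every $\lambda$-dense shading is two-ends at a scale slightly below $\lambda$, so Theorem \ref{mainThm} contains a maximal function estimate.

\begin{cor}\label{maxCor}
Let $F$ be as in Theorem \ref{mainThm}, and let $T_f\subset\RR^{m+1}$ be the $\delta$-neighborhood of the curve $\theta\mapsto(\theta,\jet f(\theta))$. Then, with $C=C(k)$,
\[
\int\Big(\sum_{f\in F}\mathbf 1_{T_f}\Big)^{1+1/d}\le\delta^{m-C\eps}\,\#F.
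\]
\end{cor}

\noindent\emph{Remarks.}
\begin{enumerate}[\bf 1.]
\item For $(k,m)=(3,1)$, Corollary \ref{maxCor} is Wolff's $L^{3/2}$ bound for circles \cite{Wolff}, in the form proved for $C^2$ curves in \cite{PYZ}. For $m=1$ and general $k$ it was proved by Zahl \cite{Zahl} for smooth families. These theorems give \eqref{mainBound} with the factor $\lambda^{k-1}$. For shadings that are two-ends at a scale $\rho\approx1$, Theorem \ref{mainThm} gives $\lambda^{(k-1)/2}$. For circles this replaces $\lambda^2$ by $\lambda$.

\item The exponent of $\lambda$ in \eqref{mainBound} is sharp for every $k$ and $m$, already for polynomials. See Appendix \ref{sharpApp}.

\item For straight lines ($k=2$), Theorem \ref{mainThm} is the two-ends Furstenberg inequality of Wang and Wu \cite{WW}. Orponen, Py\"or\"al\"a and Yi \cite{OPY} extended the Furstenberg set theorem to other two-parameter families. We use the theorem of Ren and Wang as an input, and do not reprove it. We are not aware of an earlier sharp two-ends inequality for $k\ge3$.

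\item Theorem \ref{mainThm} is sharp among all two-ends shadings, but the extremal shadings are far from satisfying a Frostman condition. We do \emph{not} determine the least Hausdorff dimension of an $(s,t)$-Furstenberg set of curves when $k\ge3$. See \cite{FLO,GHORT,Xie} for that problem when $k=3$, and \cite{CSWZ} for shadings of lines and planes that branch at almost every scale.
\end{enumerate}

\subsection{From incidences to restricted projections}
As in \cite{KOV,PYZ}, a point $z\in\RR^k$ is identified with the function $f_z(\theta)=z\cdot\gamma(\theta)$. Then $\pi_\theta(z)=\jet f_z(\theta)$, and an exceptional $\theta$ is a place where the corresponding curves overlap heavily. If the exceptional set is not concentrated in an interval of length $\rho$, it provides two-ends shadings, and \eqref{mainBound} bounds its size. Otherwise we delete that interval and start again. The details are in Section \ref{reductionSec}.

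\subsection{Proof sketch of Theorem \ref{mainThm}}
We sort the pairs $(f,\theta)$ into boxes, by recording $\theta$ to precision $\delta^w$ and $f^{(j)}(\theta)$ to precision $\delta^{a_j}$. The number of occupied boxes is $\delta^{-H(w,a)}$. As $\delta\to0$, the \emph{branching function} $H$ becomes Lipschitz and submodular. We follow the boxes with $w=u$ and $a_j=x-ju$, and regard $u\in[0,1]$ as time. At time $0$ these boxes are balls in $C^n$, which are controlled by \eqref{KT}. At time $1$ they count the points of $E$.

Let $p_j(x,u)=\partial H/\partial a_j\in[0,1]$. Submodularity says that $p_j$ is carried along the $x$-axis with speed $j$, and that mass can pass from a higher speed to a lower one, but not back. We think of $p_m,\dots,p_{k-1}$ as particles: they record branching that $\jet f$ does not see. We think of $1-p_0,\dots,1-p_{m-1}$ as holes: they record unused room in $\RR^m$. The curves can overlap only to the extent that particles overtake holes. We measure this by a quantity $\Lambda(u)$, defined as a minimum over $x$, which can decrease at rate at most $d$.

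Suppose the shadings have dimension $s(u)>0$ at scale $\delta^u$. Then near almost every $(x,u)$, two consecutive derivatives behave like the height and slope of a line. A two-point count gives $p_0\ge\dots\ge p_{k-1}$. The Ren--Wang theorem gives $p_m+(1-p_{m-1})\le1-s(u)$ wherever particles and holes are both present. The first fact, combined with transport, shows that $\Lambda$ decreases at average rate at most $d/2$ across any subsequent range of scales. The second should improve the rate at time $u$ to $(1-s(u))d/2$.

The main difficulty is that the second fact is a nonconvex condition that holds only almost everywhere, whereas the minimum defining $\Lambda$ may always be attained at a corner of $H$. We therefore replace the minimum by an integral with an exponential weight. When the weighted particle density is differentiated in time, all terms involving second derivatives of $H$ have a favorable sign. What remains is the rate at which particles meet holes, and this can be estimated pointwise with the sharp constant.

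Limits of submodular branching functions of several scales were used by Cohen, Pohoata and Zakharov \cite{CPZ} for points and lines in the plane. Our transport inequality has the form of the kinetic formulation of conservation laws due to Lions, Perthame and Tadmor \cite{LPT}, and the quadratic interaction term is of the kind used by Bony \cite{Bony} for discrete velocity models. No results from these papers are needed.

\subsection{Notation}
Implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $k$, $K$ and $\gamma$. Inequalities between vectors, and the operations $\wedge$ (minimum) and $\vee$ (maximum), are taken coordinatewise. We write $\partial_j$ for $\partial/\partial a_j$.

\section{From Theorem \ref{mainThm} to Theorem \ref{projThm} and Corollary \ref{maxCor}}\label{reductionSec}

\begin{proof}[Proof of Theorem \ref{projThm}]
By \eqref{torsion} and compactness, both $\|f_z-f_{z'}\|_{C^n}$ and $\sum_{j<k}|(f_z-f_{z'})^{(j)}(\theta)|$ are comparable to $|z-z'|$, uniformly in $\theta$. Thus $\{f_z\colon z\in Z\}$ is cinematic of order $k$, and it satisfies \eqref{KT} with $2\eps$ in place of $\eps$.

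Suppose that $\Theta'\subset\Theta$ is nonempty and $(\rho,4\eps)$-two-ends. Put $\lambda_0=\delta\#\Theta'$ and $Y(f_z)=\{\theta\in\Theta'\colon z\in Z_\theta\}$. The total size of these shadings is at least $\delta^\eps\#Z\#\Theta'$. Discard those $z$ with $\#Y(f_z)<\delta^{2\eps}\#\Theta'$; this removes at most half of the total. The remaining shadings are $(\rho,2\eps)$-two-ends and $\max(\delta,\delta^{2\eps}\lambda_0)$-dense. Theorem \ref{mainThm}, with $2\eps$ in place of $\eps$, gives
\[
A^{-1}\#Z\#\Theta'\gtrsim|E|_\delta\gtrsim\delta^{5\eps}(\rho\delta^{2\eps}\lambda_0)^{d/2}\#Z\#\Theta'.
\]
Since $d\ge1$, this implies \eqref{projBound}.

Consequently, as long as the remaining part of $\Theta$ violates \eqref{projBound}, some interval of length $\rho$ contains more than a $\delta^{4\eps}$ fraction of it. Remove that interval. The process stops after $O(\delta^{-4\eps}|\log\delta|)\le\delta^{-5\eps}$ steps. Sharpness is proved in Appendix \ref{sharpApp}.
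\end{proof}

\begin{proof}[Proof of Corollary \ref{maxCor}]
For $\theta\in I_\delta$ and a cube $q$ of the $\delta$-grid in $\RR^m$, let $\mu(\theta,q)=\#\{f\in F\colon\jet f(\theta)\in q\}$. The curves are $O(1)$-Lipschitz, so the integral is $\lesssim\delta^{m+1}\sum\mu(\theta,q)^{1+1/d}$. Fix a dyadic number $\mu$, and let $X_\mu$ be the set of pairs $(f,\theta)$ that are counted by some $\mu(\theta,q)\in[\mu,2\mu)$. It suffices to show that $\mu^{1/d}\#X_\mu\le\delta^{-1-O(\eps)}\#F$.

Let $Y(f)=\{\theta\colon(f,\theta)\in X_\mu\}$. There is a $\lambda\in[\delta,1]$ for which the functions with $\#Y(f)\sim\lambda/\delta$ account for a fraction $\gtrsim|\log\delta|^{-1}$ of $X_\mu$, and have $\lambda$-dense shadings. In particular $\#X_\mu\lesssim|\log\delta|(\lambda/\delta)\#F$, so it is enough to prove $\mu\le\delta^{-O(\eps)}\lambda^{-d}$. Put $\rho=\delta^\eps\lambda/2$. If $\rho<\delta$, the claim follows from $\mu\le\#F\lesssim\delta^{-m-\eps}$ and $d\ge m$. If $\rho\ge\delta$, then these shadings are $(\rho,\eps)$-two-ends. As $|E|_\delta\lesssim\#X_\mu/\mu$, the claim follows from \eqref{mainBound}.
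\end{proof}

\section{The branching function of a cinematic family}\label{branchSec}
In this section we attach a Lipschitz function to a hypothetical sequence of counterexamples to Theorem \ref{mainThm}, and reduce the theorem to a statement about that function.

\subsection{Boxes}
Define
\[
\Omega=\{(w,a)\in[0,1]\times\RR^k\colon 0\le a_{j-1}-a_j\le w\text{ for }1\le j\le k-1\},
\]
where $a=(a_0,\dots,a_{k-1})$. This set is convex and closed under $\vee$. Let $\cF$ be a cinematic family.

\begin{lem}\label{taylor}
Let $(w,a)\in\Omega$, let $f,g\in\cF$, and let $h=f-g$. Suppose $|h^{(j)}(\theta)|\lesssim\delta^{a_j}$ for all $j<k$. Then $\|h\|_{C^n}\lesssim\delta^{a_{k-1}}$, and $|h^{(j)}(\theta')|\lesssim\delta^{a_j}$ whenever $j<k$ and $|\theta'-\theta|\lesssim\delta^w$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{cin}, because $a_{k-1}$ is the smallest of the $a_j$. Taylor's theorem then gives $|h^{(j)}(\theta')|\lesssim\sum_{i=j}^{k-1}\delta^{a_i+(i-j)w}$, and $a_i+(i-j)w\ge a_j$.
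\end{proof}

Let $\omega=(w,a)\in\Omega$. An \emph{$\omega$-box} is a set of the form
\[
\big\{(g,\theta')\in\cF\times I_\delta\colon|\theta'-\theta|\le C\delta^w,\ |(g-f)^{(j)}(\theta)|\le C\delta^{a_j}\text{ for all }j<k\big\},
\]
with $f\in\cF$ and $C=O(1)$. By Lemma \ref{taylor}, at the cost of enlarging $C$ we may take any element of the box as its center $(f,\theta)$, and we may compare the derivatives at any point within $O(\delta^w)$ of $\theta$.

We also need partitions. Put $\theta_w=\delta^w\lfloor\theta/\delta^w\rfloor$. Let $\cQ(\omega)$ be the partition of $\cF\times I_\delta$ according to the values of
\[
\theta_w\quad\text{and}\quad\lfloor\delta^{-a_j}f^{(j)}(\theta_w)\rfloor,\quad 0\le j<k.
\]
Let $\cR(w)$ be the partition according to the values of $f$ and $\theta_w$. The following facts are immediate from Lemma \ref{taylor}. Here $\omega,\omega'\in\Omega$.
\begin{enumerate}[(B1)]
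\item Each cell of $\cQ(\omega)$ lies in an $\omega$-box.
\item If $\omega\le\omega'$, then an $\omega$-box meets $O(\delta^{-\|\omega'-\omega\|_1})$ cells of $\cQ(\omega')$, and the union of these cells lies in an $\omega$-box.
\item The intersection of an $\omega$-box and an $\omega'$-box lies in an $(\omega\vee\omega')$-box.
\end{enumerate}

\subsection{Passing to a limit}
We use a standard uniformization lemma.

\begin{lem}\label{uniform}
Let $\cP_1,\dots,\cP_\nu$ be partitions of a finite nonempty set $X$, and let $L=1+\log_2\#X$. Then there is $X'\subset X$ with $\#X'\ge\#X/(2L^\nu)$ so that, for each $i$, the nonempty sets $P\cap X'$ with $P\in\cP_i$ have the same size up to a factor $4\nu L^\nu$.
\end{lem}
\begin{proof}
By pigeonholing there are numbers $\mu_i$ and a set $X_1$ with $\#X_1\ge L^{-\nu}\#X$, so that each cell of $\cP_i$ that meets $X_1$ has size in $[\mu_i,2\mu_i)$. There are at most $\#X/\mu_i$ such cells. Whenever a cell of some $\cP_i$ has fewer than $\mu_i/(2\nu L^\nu)$ elements left in $X_1$, delete them. In total at most $\#X/(2L^\nu)$ elements are deleted.
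\end{proof}

Suppose that Theorem \ref{mainThm} is false for some $k,m,K,\eps$. Then there are counterexamples $(F,Y,\lambda,\rho)$ along a sequence $\delta\to0$. The notation $o(1)$ refers to this sequence. After passing to a subsequence,
\[
\lambda=\delta^{\ell+o(1)},\qquad\rho=\delta^{w_*+o(1)},\qquad\ell,w_*\in[0,1].
\]
Let $X=\{(f,\theta)\colon f\in F,\ \theta\in Y(f)\}$. By \eqref{KT}, $\log\#X\lesssim(1+\eps)|\log\delta|$. List the partitions $\cQ(\omega)$ and $\cR(w)$ with rational parameters, and apply Lemma \ref{uniform} to the first $\nu(\delta)$ of them, where $\nu(\delta)\to\infty$ slowly. From now on all cells and boxes are intersected with the resulting set $X'$, and empty cells are ignored. We have $\#X'=\delta^{o(1)}\#X$. A diagonal argument provides numbers $H(\omega)$, $S(w)$ and $h_0$, with $S(0)=0$, so that for all rational parameters:
\begin{itemize}
\item $\cQ(\omega)$ has $\delta^{-H(\omega)+o(1)}$ cells, each of size $\delta^{H(\omega)+o(1)}\#X'$;
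\item $\cR(w)$ has $\delta^{-h_0-S(w)+o(1)}$ cells, each of size $\delta^{h_0+S(w)+o(1)}\#X'$.
\end{itemize}
Thus $\delta^{-h_0}$ counts the curves, and $S$ is the branching function of their shadings. By (B2), for rational $\omega\le\omega'$,
\begin{equation}\label{boxCount}
\begin{gathered}
\text{an $\omega$-box has at most $\delta^{H(\omega)-o(1)}\#X'$ elements,}\\
\text{and it meets at most $\delta^{H(\omega)-H(\omega')-o(1)}$ cells of $\cQ(\omega')$.}
\end{gathered}
\end{equation}

\begin{lem}\label{props}
For rational parameters the following hold.
\begin{enumerate}[(a)]
\item $0\le H(\omega')-H(\omega)\le\|\omega'-\omega\|_1$ if $\omega\le\omega'$, and $0\le S(w')-S(w)\le w'-w$ if $w\le w'$.
\item $H(\omega\vee\omega')+H(\omega\wedge\omega')\le H(\omega)+H(\omega')$ if $\omega,\omega',\omega\wedge\omega'\in\Omega$.
\item $H(w',a)-H(w,a)\ge S(w')-S(w)$ if $(w,a)\in\Omega$ and $w\le w'\le1$.
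\item $H(w,a)$ does not depend on $a$ in the region $a\le0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from (B1)--(B3) and the definition of $\cR$. Part (d) holds because the functions in $F$ are bounded in $C^n$.

Say that $\cP$ \emph{controls} $\cP'$ if each cell of $\cP$ meets $O(1)$ cells of $\cP'$. Let $\mathbf H$ denote Shannon entropy for the uniform measure on $X'$. Suppose $\cP_1$ and $\cP_2$ each control $\cP_0$, and their common refinement controls $\cP_3$. Submodularity of entropy gives
\[
\mathbf H(\cP_3)+\mathbf H(\cP_0)\le\mathbf H(\cP_1)+\mathbf H(\cP_2)+O(1).
\]
We apply this with $(\cP_0,\cP_1,\cP_2,\cP_3)$ equal to
\[
\big(\cQ(\omega\wedge\omega'),\cQ(\omega),\cQ(\omega'),\cQ(\omega\vee\omega')\big)\quad\text{and}\quad\big(\cQ(w,a),\cQ(w',a),\cR(w),\cR(w')\big).
\]
Dividing by $\log(1/\delta)$ and using the uniformity of $X'$, we obtain (b) and (c).
\end{proof}

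By (a), $H$ and $S$ extend to Lipschitz functions on $\Omega$ and $[0,1]$. We next translate the hypotheses of Theorem \ref{mainThm}.

\begin{lem}\label{translate}
Let $a^*=(1,\dots,1,0,-1,\dots,m-k+1)$, with $m$ entries equal to $1$. Then
\begin{gather}
S(1)\ge1-\ell,\qquad S(w_*)\ge\eps,\label{Sbounds}\\
H(0,(x,\dots,x))\ge h_0-\eps-m(1-x)\quad\text{for }x\le1,\label{initial}\\
|E|_\delta\ge\delta^{h_0+S(1)-H(1,a^*)+o(1)}\#X.\label{final}
\end{gather}
\end{lem}
\begin{proof}
The cells of $\cR(1)$ are singletons, so $\#X=\delta^{-h_0-S(1)+o(1)}$. Since $\#X\ge(\lambda/\delta)\#F$ and $\#F\ge\delta^{-h_0+o(1)}$, we get $S(1)\ge1-\ell$.

Some $f$ retains a $\delta^{o(1)}$ fraction of $Y(f)$ in $X'$. Let $w>w_*$ be rational, or let $w=1$. By the two-ends condition, the pairs $(f,\theta)\in X'$ occupy at least $\delta^{-\eps+o(1)}$ cells of $\cR(w)$. By uniformity they occupy $\delta^{-S(w)+o(1)}$ cells. Hence $S(w)\ge\eps$, and $S(w_*)\geq\eps$ by continuity.

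By Lemma \ref{taylor}, the functions in a cell of $\cQ(0,(x,\dots,x))$ lie in a ball of radius $O(\delta^x)$. Thus \eqref{initial} follows from \eqref{KT}. Finally, the pairs $(f,\theta)$ for which $(\theta,\jet f(\theta))$ lies in a given $\delta$-ball belong to a single $(1,a^*)$-box. So $|E|_\delta\ge\delta^{-H(1,a^*)+o(1)}$, which is \eqref{final}.
\end{proof}

\subsection{Reduction to a variational inequality}
It is convenient to pretend that there is full branching below scale $\delta$. For $(w,a)\in\Omega$, define
\[
G(w,a)=H\big(w,a\wedge(1,\dots,1)\big)+\sum_{j=0}^{k-1}(a_j-1)_+-S(w).
\]
By Lemma \ref{props}, $G$ is Lipschitz, and in the interior of $\Omega$ it satisfies
\begin{equation}\label{signs}
0\le\partial_jG\le1,\qquad\partial_wG\ge0,\qquad\partial_w\partial_jG\le0,\qquad\partial_i\partial_jG\le0\quad(i\ne j)
\end{equation}
in the sense of distributions. Moreover $\partial_jG=1$ where $a_j>1$, and $\partial_jG=0$ where $a<0$. Define
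\begin{gather*}
\omega(x,u)=\big(u;\ x,\ x-u,\ \dots,\ x-(k-1)u\big),\\
\Psi(x,u)=G(\omega(x,u))+\sum_{i=0}^{m-1}(1-x+iu),\qquad\Lambda(u)=\min_{x\in\RR}\Psi(x,u).
\end{gather*}
The minimum is attained, since $\Psi(\cdot,u)$ has slope $-m$ for $x<0$ and slope $k-m$ for $x>k$. The function $\Lambda$ is Lipschitz on $[0,1]$. Let $s=S'\in[0,1]$, and let $\Sigma$ be the support of the measure $s(u)\,du$. By \eqref{Sbounds}, $\Sigma$ is nonempty and $\min\Sigma\le w_*$.

\begin{prop}\label{mainProp}
We have $\displaystyle\Lambda(1)\ge\Lambda(0)-\frac d2\big(\min\Sigma+1-S(1)\big)$.
\end{prop}

This proposition implies Theorem \ref{mainThm}. Indeed, \eqref{initial} shows that $\Psi(x,0)\ge h_0-\eps$ for $x\le1$, and $\Psi(x,0)$ is increasing for $x\geq1$. So $\Lambda(0)\ge h_0-\eps$. Direct substitution gives $\Psi(m,1)=H(1,a^*)-S(1)$. Therefore
\[
H(1,a^*)-S(1)\ge\Lambda(1)\ge h_0-\eps-\tfrac d2(w_*+\ell).
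\]
Now \eqref{final} gives $|E|_\delta\ge\delta^{\eps+o(1)}(\rho\lambda)^{d/2}\#X$. This contradicts our assumption that \eqref{mainBound} fails.

\section{Transport, and the local structure of the branching function}\label{localSec}

\subsection{The transport identity}
The points $\omega(x,u)$ lie on the boundary of $\Omega$, so we smooth $G$ from the inside. Let
\[
\Gamma=\{v=(v_*;v_0,\dots,v_{k-1})\in\RR^{k+1}\colon v_{j-1}-v_j<v_*\text{ for }1\le j\le k-1\}.
\]
Let $\varphi\in C_c^\infty(\Gamma)$ be nonnegative with integral $1$, and put $G_t(\omega)=\int G(\omega+tv)\varphi(v)\,dv$. The parameter $t$ will always be a negative power of $2$. If $u$ lies in a compact subset of $(0,1)$ and $t$ is small, then $G_t$ is smooth near $\omega(x,u)$ for every $x$, and it satisfies \eqref{signs} pointwise. Define
\[
p_j(x,u)=(\partial_jG_t)(\omega(x,u)),\qquad p_*(x,u)=(\partial_wG_t)(\omega(x,u)).
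\]
The dependence on $t$ is suppressed. For small $t$, all $p_j$ vanish when $x\le-1$ and equal $1$ when $x\ge k+1$.

Under composition with $\omega(x,u)$, the operator $\partial_u+j\partial_x$ corresponds to $\partial_w+\sum_i(j-i)\partial_i$. Hence, for any real numbers $c_0,\dots,c_{k-1}$,
\begin{equation}\label{transport}
\sum_jc_j(\partial_u+j\partial_x)p_j=\sum_jc_j\,\partial_w\partial_jG_t+\sum_{i<j}(c_j-c_i)(j-i)\,\partial_i\partial_jG_t,
\end{equation}
where the right side is evaluated at $\omega(x,u)$. Only mixed derivatives appear there, so it has a definite sign for suitable $c_j$. We will use \eqref{transport} three times.

\subsection{Tangent functions are linear}
A \emph{tangent function} at $(x,u)\in\RR\times(0,1)$ is a locally uniform limit on $\overline\Gamma$, along some sequence $t\to0$, of the functions
\begin{equation}\label{blowup}
v\longmapsto t^{-1}\big(G(\omega(x,u)+tv)-G(\omega(x,u))\big).
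\end{equation}
These functions are uniformly Lipschitz, so each sequence has a convergent subsequence. Rademacher's theorem does not apply directly, since the points $\omega(x,u)$ form a null set.

\begin{lem}\label{linear}
For almost every $(x,u)$, every tangent function at $(x,u)$ is linear.
\end{lem}
\begin{proof}
Take $c_j=j+1$ in \eqref{transport}, and integrate over a compact rectangle in $\RR\times(0,1)$. The left side is bounded independently of $t$, because $0\le p_j\le1$. On the right, every mixed derivative of $G_t$ is nonpositive and has coefficient at least $1$. So each mixed derivative $\partial\partial'G_t$, evaluated at $\omega(x,u)$, is bounded in $L^1$ of the rectangle. Since the dyadic numbers $t$ are summable, $t\,\partial\partial'G_t(\omega(x,u))\to0$ almost everywhere. This quantity is the pairing of $\varphi$ with the corresponding mixed derivative of \eqref{blowup}.

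Apply this to countably many $\varphi$ whose sets of positivity cover $\Gamma$. For almost every $(x,u)$, the mixed derivatives of any tangent function $\bar G$ are nonpositive on $\Gamma$ and pair to zero with each of these $\varphi$. Hence they vanish. As $\Gamma$ is convex,
\[
\bar G(v)=g_*(v_*)+\sum_jg_j(v_j)
\]
for some Lipschitz functions $g_*,g_j$ on $\RR$.

The function $G(\omega(x,u))$ is differentiable at almost every $(x,u)$. At such a point,
\[
g_*(u')+\sum_jg_j(x'-ju')
\]
is a linear function of $(x',u')\in\RR^2$. Apply the operator $\partial_{x'}\prod_{i\ne j}(\partial_{u'}+i\partial_{x'})$, which has order $k\geq 2$. We find that $g_j^{(k)}=0$. So $g_j$ is a Lipschitz polynomial, and is therefore affine. It follows that $g_*$ is affine too.
\end{proof}

\subsection{The planar input}
We use the discretized Furstenberg set theorem in the following form. It follows from \cite[Theorem 4.1]{RW} by point-line duality and dyadic pigeonholing.

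\begin{thm}[Ren--Wang]\label{RWThm}
Let $\sigma\in(0,1]$, $T\in(0,2]$ and $\kappa>0$. There is $\eta>0$ so that the following holds for all small $\Delta>0$. Let $\mathcal L\subset[-2,2]^2$ be a nonempty finite set, with at most $\Delta^{-\eta}r^T\#\mathcal L$ points in each ball of radius $r\in[\Delta,1]$. For each $(\alpha,\beta)\in\mathcal L$, let $\nu_{\alpha,\beta}$ be a probability measure on $[0,1]$ that gives mass at most $\Delta^{-\eta}r^\sigma$ to each interval of length $r\in[\Delta,1]$. Then
\[
\big|\{(\tau,\alpha+\beta\tau)\colon(\alpha,\beta)\in\mathcal L,\ \tau\in\operatorname{supp}\nu_{\alpha,\beta}\}\big|_\Delta\ge\Delta^{\kappa-\min\{\sigma+T,\ (3\sigma+T)/2,\ \sigma+1\}}.
\]
\end{thm}

For $s\in(0,1]$, let $\cC_s$ be the compact set of vectors $(q_0,\dots,q_{k-1})$ such that
\begin{gather}
1\ge q_0\ge q_1\ge\dots\ge q_{k-1}\ge0,\label{ordered}\\
q_{m-1}=1,\quad\text{or}\quad q_m=0,\quad\text{or}\quad q_{m-1}-q_m\ge s.\label{gapCond}
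\end{gather}

\begin{lem}\label{planar}
Let $0<u<1$, and suppose that $x-ju\ne1$ for all $j$. Suppose $s=S'(u)$ exists and is positive. If $q_*v_*+\sum q_jv_j$ is a tangent function at $(x,u)$, then $(q_0,\dots,q_{k-1})\in\cC_s$.
\end{lem}
\begin{proof}
Write $a_i=x-iu$. By \eqref{signs} we have $q_i\in[0,1]$ and $q_*\ge0$. Fix $1\le j\le k-1$. We must show that $q_{j-1}\ge q_j$, and that \eqref{gapCond} holds if $j=m$. If $a_{j-1}>1$, then $q_{j-1}=1$ and there is nothing to prove. So assume $a_{j-1}<1$, and put
\[
\sigma=q_*+s,\qquad T=q_{j-1}+q_j.
\]
Then $s\le\sigma\le1$, by Lemma \ref{props}(a).

\medskip
\noindent\emph{Step 1. Choosing the scales.}
Let $\kappa>0$, and let $\eta$ be the reciprocal of an integer that is large in terms of $\kappa,\sigma,T$. Let $t$ be a small term of the sequence defining the tangent function. Let $b\in\Omega$ have first coordinate $u$, and
\[
b_i=\min(a_i,1)\quad(i\le j),\qquad b_i=a_i+t\quad(i>j).
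\]
With $e_*,e_0,\dots,e_{k-1}$ the coordinate vectors and $0\le y\le1$, define
\[
\omega_y=b+ty(e_{j-1}+e_j),\qquad\omega_y'=\omega_1+ty\,e_*,\qquad\omega''=b+t(e_*+e_{j-1}).
\]
All these points lie in $\Omega$. If $t$ is small enough, the definitions of $G$ and of the tangent function give
\begin{equation}\label{increments}
\begin{aligned}
H(\omega_y)-H(b)&=t\,(Ty+O(\eta)),\\
H(\omega'_y)-H(\omega_1)&=t\,(\sigma y+O(\eta)),\\
H(\omega'')-H(b)&=t\,(\sigma+q_{j-1}+O(\eta)).
\end{aligned}
\end{equation}
These relations survive a small perturbation of $(x,u)$, so we may take $(x,u)$ rational. We use them only when $y$ is a multiple of $\eta$; intermediate scales cost a factor $\Delta^{-O(\eta)}$ below. Now take $\delta$ so far along our sequence that the $o(1)$ terms for these finitely many parameters are below $\eta t$. Put $\Delta=\delta^t$.

\medskip
\noindent\emph{Step 2. Lines and points.}
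Fix a cell $Q$ of $\cQ(b)$ and a function $f_0$ that occurs in it. Let $\theta^0$ be the common value of $\theta_u$ on $Q$, and let $J=[\theta^0,\theta^0+\delta^u]\cap[0,1]$. Call a cell of $\cQ(\omega_1)$ a \emph{line} if it meets $Q$. Call a cell of $\cQ(\omega'')$ a \emph{point} if it meets some line. All lines lie in one $b$-box. For $(f,\theta)$ in a line, put $h=f-f_0$ and
\[
\tau=\frac{\theta-\theta^0}{\delta^u},\qquad\alpha=\frac{h^{(j-1)}(\theta^0)}{\delta^{a_{j-1}}},\qquad\beta=\frac{h^{(j)}(\theta^0)}{\delta^{a_j}},\qquad\xi=\frac{h^{(j-1)}(\theta)}{\delta^{a_{j-1}}}.
\]
The lines correspond to distinct squares of a $\Delta$-grid in the $(\alpha,\beta)$-plane, and these squares lie in $[-2,2]^2$. By Lemma \ref{taylor}, $(\tau,\xi)$ varies by $O(\Delta)$ on each point. From \eqref{boxCount} and \eqref{increments} we obtain three estimates.
\begin{enumerate}[(i)]
\item There are at least $\Delta^{-T+O(\eta)}$ lines, since they cover $Q$. At most $\Delta^{-T(1-y)-O(\eta)}$ of them have $(\alpha,\beta)$ in a given ball of radius $\Delta^y$, since such lines lie in one $\omega_y$-box.
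\item For each line $L$, let $\nu_L$ be the distribution of $\tau$ on $L$. Then $\nu_L$ gives mass at most $\Delta^{\sigma y-O(\eta)}$ to an interval of length $\Delta^y$, since the corresponding part of $L$ lies in one $\omega'_y$-box.
\item There are at most $\Delta^{-\sigma-q_{j-1}-O(\eta)}$ points.
\end{enumerate}

\medskip
\noindent\emph{Step 3. Proof that $q_{j-1}\ge q_j$.}
By (ii), two independent samples from $\nu_L$ are $\Delta^\kappa$-separated with probability at least $1/2$. Using (ii) again with $y=1$, we see that each line meets at least $\Delta^{-2\sigma+O(\eta)}$ pairs of points whose values of $\tau$ differ by $\gtrsim\Delta^\kappa$.

We claim that such a pair of points meets $O(\Delta^{-2\kappa})$ common lines. Take functions from two of these lines, and let $g$ be their difference. Then $|g^{(j-1)}|\lesssim\delta^{a_{j-1}}\Delta$ at two places in $J$ that are $\gtrsim\delta^u\Delta^\kappa$ apart. By the mean value theorem,
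\begin{equation}\label{mvt}
|g^{(j)}|\lesssim\delta^{a_j}\Delta^{1-\kappa}
\end{equation}
at some place in $J$. In fact \eqref{mvt} holds on all of $J$. If $j<k-1$, this is because $|g^{(j+1)}|\lesssim\delta^{b_{j+1}}=\delta^{a_j-u}\Delta$ on $J$. If $j=k-1$, then the lower derivatives of $g$ are $O(\delta^{a_j+u})$ on $J$, and we apply \eqref{cin} at the place where \eqref{mvt} is known. Integrating, we get $|g^{(j-1)}|\lesssim\delta^{a_{j-1}}\Delta^{1-\kappa}$ on $J$. So the two lines have the same $(\alpha,\beta)$ up to $O(\Delta^{1-\kappa})$, which proves the claim.

Counting pairs of points on a common line, and using (i) and (iii), we find that
\[
T+2\sigma\le2(\sigma+q_{j-1})+2\kappa+O(\eta).
\]
Since $\kappa$ and $\eta$ can be arbitrarily small, $q_j\le q_{j-1}$.

\medskip
\noindent\emph{Step 4. Proof of \eqref{gapCond}.}
Let $j=m$, and suppose $q_m>0$ and $q_{m-1}<1$. We have $|h^{(m+1)}|\lesssim\delta^{a_m-u}\Delta$ on $J$. If $m<k-1$, this is the bound $\delta^{b_{m+1}}$ from Lemma \ref{taylor}. If $m=k-1$, then $n=k$, and it follows from $\|h\|_{C^n}\lesssim\delta^{a_m}$ and $t\le u$. Taylor's theorem now gives
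\[
\xi=\alpha+\beta\tau+O(\Delta).
\]
Choose one value of $(\alpha,\beta)$ from each line. By (i) and (ii), Theorem \ref{RWThm} applies. The set in its conclusion is covered by $O(1)$ balls of radius $\Delta$ for each point. Comparing with (iii), and letting $\kappa,\eta\to0$, we obtain
\[
q_{m-1}\ge\min\{T,\ (\sigma+T)/2,\ 1\}.
\]
The first and third terms are larger than $q_{m-1}$. Hence $q_{m-1}\ge(\sigma+T)/2$, that is, $q_{m-1}-q_m\ge\sigma\ge s$.
\end{proof}

From now on $\varphi$ is fixed. If the functions \eqref{blowup} converge to a linear function along a sequence of $t$, then the numbers $p_j(x,u)$ converge to its coefficients. Lemmas \ref{linear} and \ref{planar} therefore have the following consequence.

\begin{cor}\label{aeCor}
For almost every $(x,u)$ with $s(u)>0$, the distance from $(p_0,\dots,p_{k-1})(x,u)$ to $\cC_{s(u)}$ tends to $0$ as $t\to0$.
\end{cor}

\section{Proof of Theorem \ref{mainThm}}\label{proofSec}
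It remains to prove Proposition \ref{mainProp}. Define $\Psi_t$ in the same way as $\Psi$, with $G_t$ in place of $G$. Then $\Psi_t=\Psi+O(t)$. Put $z_i=1-p_i$ for $i<m$, and
\[
P=\sum_{j\ge m}p_j,\qquad P_1=\sum_{j\ge m}jp_j,\qquad V=\sum_{i<m}z_i,\qquad V_1=\sum_{i<m}iz_i.
\]
Thus $P$ is the density of particles, $V$ is the density of holes, and
\begin{equation}\label{PsiDer}
\partial_x\Psi_t=P-V,\qquad\partial_u\Psi_t=p_*-P_1+V_1.
\end{equation}
We bound the decrease of $\Lambda$ in three regimes. By continuity, in each case it suffices to consider times in $(0,1)$.

\subsection{Before the shadings branch}
\begin{lem}\label{trivial}
If $0\le u_1\le u_2\le1$, then $\Lambda(u_2)\ge\Lambda(u_1)-d\,(u_2-u_1)$.
\end{lem}
\begin{proof}
Let $c=k-m-\frac12$. By \eqref{PsiDer} and $p_*\ge0$,
\[
(\partial_u+c\,\partial_x)\Psi_t\ge-\sum_{j\ge m}(j-c)_+-\sum_{i<m}(c-i)_+.
\]
With $\mu=\min(m,k-m)$, the nonzero terms come from the $\mu$ largest and the $\mu$ smallest indices in $\{0,\dots,k-1\}$. So the right side equals $-\mu(k-\mu)=-d$. Integrate along lines of slope $c$ and let $t\to0$.
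\end{proof}

\subsection{After a scale at which the shadings branch}
\begin{lem}\label{gap}
If $u_1\in\Sigma$ and $u_1\le u_2\le1$, then $\Lambda(u_2)\ge\Lambda(u_1)-\frac d2(u_2-u_1)$.
\end{lem}
\begin{proof}
Every neighborhood of a point of $\Sigma$ meets $\{s>0\}$ in positive measure. By continuity and Fubini's theorem, we may therefore assume that $0<u_1<u_2<1$, that $s(u_1)>0$, and that the conclusion of Corollary \ref{aeCor} holds at $(y,u_1)$ for almost every $y$.

Fix $x$, and put $x_j(u)=x-j(u_2-u)$ and $y_0=\min(-1,x-k)$. Consider
\[
M(u)=G_t(\omega(y_0,u))+\sum_j\int_{y_0}^{x_j(u)}p_j(y,u)\,dy.
\]
Then $M(u_2)=G_t(\omega(x,u_2))$. Since all $p_j$ vanish at $y_0$,
\[
M'(u)=p_*(y_0,u)+\int_{y_0}^x\sum_j\mathbf 1_{\{y<x_j(u)\}}(\partial_u+j\partial_y)p_j\,dy.
\]
The weights $c_j=\mathbf 1_{\{y<x_j(u)\}}$ lie in $[0,1]$ and are nonincreasing in $j$. By \eqref{transport} and \eqref{signs}, the integrand is at least $\sum_j\partial_w\partial_jG_t=\partial_yp_*$. Hence $M'(u)\ge p_*(x,u)\ge0$, and $M(u_2)\ge M(u_1)$.

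If $(q_j)$ satisfies \eqref{ordered}, then Chebyshev's sum inequality gives $\sum_jc_jq_j\ge\frac1k(\sum_jc_j)(\sum_jq_j)$. We apply this at time $u_1$, using Corollary \ref{aeCor} and dominated convergence. Writing $g=u_2-u_1$ and letting $t\to0$, we get
\[
G(\omega(x,u_2))\ge\frac1k\sum_{j=0}^{k-1}G(\omega(x-jg,u_1)).
\]
In terms of $\Psi$, this says
\[
\Psi(x,u_2)\ge\frac1k\sum_{j=0}^{k-1}\Psi(x-jg,u_1)-\frac{m(k-1)}2g+\frac{m(m-1)}2g\ge\Lambda(u_1)-\frac d2g.\qedhere
\]
\end{proof}

\subsection{While the shadings branch}
Define the interaction rate $B$ and the weighted density $N$ by
\[
B=VP_1-V_1P=\sum_{i<m\le j}(j-i)z_ip_j,\qquad N=\frac{(k-m)P+mV}{k}.
\]
These are functions of the vector $p=(p_0,\dots,p_{k-1})$.

\begin{lem}\label{algebra}
If $p\in[0,1]^k$, then $B\le k^3N$. If $p\in\cC_s$, then $B\le\frac d2(1-s)N$.
\end{lem}
\begin{proof}
In general $B\le kVP\le k^2P\le k^3N$. Let $p\in\cC_s$. If $P=0$ or $V=0$, then $B=0$. Otherwise \eqref{ordered} shows that $p_m>0$ and $p_{m-1}<1$. So by \eqref{ordered} and \eqref{gapCond},
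\begin{equation}\label{PV}
\frac P{k-m}+\frac Vm\le p_m+z_{m-1}\le1-s.
\end{equation}
Since $p_j$ is nonincreasing and $z_i$ is nondecreasing, $P_1\le\frac{m+k-1}2P$ and $V_1\ge\frac{m-1}2V$. Thus $B\le\frac k2PV$. Next,
\[
\big(mP+(k-m)V\big)\big((k-m)P+mV\big)=k^2PV+d\,(P-V)^2\ge k^2PV.
\]
The first factor on the left is at most $d(1-s)$, by \eqref{PV}. The second equals $kN$. Hence $kPV\le d(1-s)N$.
\end{proof}

\begin{lem}\label{lyapunov}
For almost every $u$ with $s(u)>0$, we have $\Lambda'(u)\ge-\frac d2(1-s(u))$.
\end{lem}
\begin{proof}
Let $\psi=\frac d2(1-s)$ where $s>0$, let $\psi=k^3$ elsewhere, and put $\Phi(u)=\int_0^u\psi$. It suffices to show that $\Lambda+\Phi$ is nondecreasing. Fix $0<u_1<u_2<1$ and $R\ge1$, and define
\[
W(x,u)=e^{-R(\Psi_t(x,u)+\Phi(u))},\qquad L(u)=\int_\RR WP\,dx.
\]
The weight $W$ decays exponentially as $|x|\to\infty$, uniformly for small $t$. By \eqref{PsiDer}, $\partial_xW=-RW(P-V)$. In particular $\int W(P-V)\,dx=0$, so
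\begin{equation}\label{equalMass}
L(u)=\int WV\,dx=\int WN\,dx.
\end{equation}

Take $c_j=\mathbf 1_{\{j\ge m\}}$ in \eqref{transport}. By \eqref{signs},
\[
\partial_uP+\partial_xP_1\le0.
\]
Using this, an integration by parts, and \eqref{PsiDer}, we find that for almost every $u$,
\begin{align*}
L'(u)&\le\int(\partial_xW)P_1\,dx-R\int W(p_*-P_1+V_1+\psi)P\,dx\\
&=R\int W\big(B-(p_*+\psi)P\big)\,dx\\
&\le R\int W(B-\psi N)\,dx.
\end{align*}
The last line uses $p_*\ge0$ and \eqref{equalMass}. The positive part of $B-\psi N$ is bounded. By Lemma \ref{algebra} and Corollary \ref{aeCor}, it tends to $0$ almost everywhere as $t\to0$. Dominated convergence gives
\begin{equation}\label{Lmono}
\limsup_{t\to0}\big(L(u_2)-L(u_1)\big)\le0.
\end{equation}

It remains to compare $L$ with the maximum of $W$. On the one hand, \eqref{equalMass} gives
\[
L(u)=\frac12\int W(P+V)\,dx\ge\frac1{2R}\int|\partial_xW|\,dx\ge\frac1R\max_xW(x,u).
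\]
On the other hand, $P\le k$, and outside $[-1,k+1]$ the weight decays at exponential rate at least $1$. So $L(u)\le k(k+4)\max_xW(x,u)$. As $t\to0$, the maximum tends to $e^{-R(\Lambda+\Phi)(u)}$. Thus \eqref{Lmono} implies
\[
(\Lambda+\Phi)(u_2)\ge(\Lambda+\Phi)(u_1)-R^{-1}\log\big(k(k+4)R\big).
\]
Now let $R\to\infty$.
\end{proof}

\subsection{Conclusion}
Let $u_0=\min\Sigma$. At almost every $u\in\Sigma$ we have $\Lambda'(u)\ge-\frac d2(1-s(u))$. This follows from Lemma \ref{lyapunov} if $s(u)>0$, and from Lemma \ref{gap} if $s(u)=0$. Each component of $[u_0,1]\setminus\Sigma$ is an interval on which $s=0$ and whose left endpoint lies in $\Sigma$. By Lemma \ref{gap}, the integral of $\Lambda'$ over it is at least $-\frac d2$ times its length. On $[0,u_0]$ we use Lemma \ref{trivial}. Since $\Lambda$ is Lipschitz and $S(u_0)=0$,
\[
\Lambda(1)-\Lambda(0)\ge-d\,u_0-\frac d2\int_{u_0}^1(1-s(u))\,du=-\frac d2\big(u_0+1-S(1)\big).
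\]
This proves Proposition \ref{mainProp}, and with it Theorem \ref{mainThm}. \qed

\appendix
\section{Sharpness of the exponents}\label{sharpApp}
Let $\gamma(\theta)=(1,\theta,\dots,\theta^{k-1})$, so that $f_z$ is the polynomial with coefficient vector $z$.

\begin{prop}\label{example}
Let $\eps>0$ be small in terms of $k$, and let $\delta$ be sufficiently small. Let $M=\nu^k\le\delta^{-1/k}$, where $\nu\ge4$ is an integer. Then there are a set $Z\subset B(0,1)$ satisfying \eqref{KTZ} and a set $\Theta\subset I_\delta$ with the following properties.
\begin{enumerate}[(a)]
\item $\delta\#\Theta\sim M^{-1}$, and each interval of length $\delta^{6\eps}$ contains $O(\delta^{6\eps}\#\Theta)$ points of $\Theta$.
\item $|\pi_\theta(Z)|_\delta\le\delta^{-O(\eps)}M^{-d/2}\#Z$ for every $\theta\in\Theta$.
\end{enumerate}
\end{prop}

Take $M\sim\delta^{-1/k}$, $\rho=\delta^{6\eps}$ and $Y(f_z)=\Theta$, and let $\eps\to0$. We see that the exponent of $\lambda$ in \eqref{mainBound} cannot be lowered. Removing $\delta^{-5\eps}$ intervals of length $\rho$ leaves most of $\Theta$, so the exponent $2/d$ in \eqref{projBound} cannot be increased.

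\begin{proof}
Let $N=\nu^m=M^{m/k}$, and define
\[
D=\Big\{\frac1N\sum_{l=0}^{k-2}c_lM^{-l}\colon c_l\in\{0,\dots,N-1\}\Big\},\qquad Z=\delta M^{k-1}\cdot D^k.
\]
Then $\#Z=N^{k(k-1)}=M^{m(k-1)}$. If $0\le l\le k-2$ and $M^{-l-1}\le r\le M^{-l}$, an interval of length $r$ contains
\[
\lesssim(1+rM^lN)N^{k-2-l}\lesssim(rM^{k-1})^{m/k}
\]
points of $D$. Taking $k$-th powers and rescaling gives \eqref{KTZ}.

Let $q=\lceil\delta^{-6\eps}\rceil$, and let $\Theta$ consist of the points of $I_\delta$ in the intervals $[\frac eq,\frac eq+\frac1{qM}]$, for integers $0\le e<q$. Then (a) holds. Fix $\theta$ in the $e$-th interval, and put $g_z=f_z/(\delta M^{k-1})$ for $z\in Z$. For each $j$,
\[
q^{k-1}g_z^{(j)}(e/q)=\frac1N\sum_{l=0}^{k-2}c'_lM^{-l},\qquad c_l'\in\ZZ,\quad|c'_l|\lesssim q^{k-1}N.
\]
The first $k-1-j$ of these integers determine $g_z^{(j)}(e/q)$ up to $O(M^{-(k-1-j)})$. Recording them for all $j$ divides $Z$ into at most $q^{O(1)}N^{k(k-1)/2}$ classes. By Taylor's formula, $g_z^{(i)}(\theta)$ varies by $O(M^{-(k-1-i)})$ on each class. Equivalently, $f_z^{(i)}(\theta)$ varies by $O(\delta M^i)$. Hence
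\[
|\pi_\theta(Z)|_\delta\le q^{O(1)}M^{m(k-1)/2}M^{m(m-1)/2}=\delta^{-O(\eps)}M^{-d/2}\#Z.\qedhere
\]
\end{proof}

\end{document}
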